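\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{fullpage}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{algorithm}
\usepackage{algpseudocode}
\algtext*{EndWhile}
\algtext*{EndIf}
\algtext*{EndFor}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\opt}{\mathrm{opt}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\loss}{\mathrm{loss}}
\newcommand{\search}{\mathrm{search}}
\newcommand{\dem}[1]{\langle #1\rangle}

\begin{document}
\title{On Approximating the Santa Claus Problem within a Constant Factor}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The Santa Claus problem is a basic question about dividing indivisible goods: Given players $P$, items $J$ and a valuation $f_p$ for each player $p$, we have to distribute the items so that the smallest value received by a player is as large as possible. Whether it can be approximated within a constant factor is a long-standing open problem. The best published ratio for additive valuations, due to Chakrabarty, Chuzhoy and Khanna, is polylogarithmic and takes quasi-polynomial time.

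In this paper, we give a deterministic $O(1)$-approximation algorithm with running time $n^{O(\log n)}$, where $n=|P|+|J|$. It works for all monotone submodular valuations given by value oracles. This settles the question for quasi-polynomial time algorithms.

By a known reduction, the result also yields a quasi-polynomial time $(2-\delta)$-approximation, for an absolute constant $\delta>0$, for makespan minimization on unrelated machines with two processing times.
\end{abstract}

\section{Introduction}

In the \emph{Santa Claus} problem, also called max-min fair allocation, we are given a set $P$ of players, a set $J$ of items and a valuation $f_p:2^J\to\R_{\ge0}$ for every $p\in P$. We look for disjoint bundles $(B_p)_{p\in P}$ maximizing $\min_p f_p(B_p)$. In the classical version the valuations are additive, and the values of an item for different players are unrelated. The problem is NP-hard to approximate within a factor better than $2$~\cite{BD05}. Whether some constant factor can be achieved is one of the best-known open questions in scheduling and fair allocation; see \cite{BR23,BLMRS24}.

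Much of the literature deals with the \emph{restricted assignment} case, where an item has the same value for all players who want it. Bansal and Sviridenko~\cite{BS06} introduced the configuration LP for this case, Feige~\cite{Fei08} showed that its integrality gap is constant, and constant-factor algorithms followed (see, e.g., \cite{AKS17,DRZ20}). For unrelated values the gap of this LP is polynomial~\cite{BS06}. Bateni, Charikar and Guruswami~\cite{BCG09} isolated the difficulty in a special case, the \emph{Max-Min Degree Arborescence} problem, for which they gave a polylogarithmic approximation in quasi-polynomial time and an $n^{\delta}$-approximation in time $n^{O(1/\delta)}$. Chakrabarty, Chuzhoy and Khanna~\cite{CCK09} obtained such guarantees for all additive valuations, and Bamas, Morell and Rohwedder~\cite{BMR25} for monotone submodular ones.

More recently, Bamas and Rohwedder~\cite{BR23} gave a quasi-polynomial time $\poly(\log\log n)$-approximation for Max-Min Degree Arborescence. They left a sublogarithmic ratio for the general problem open, and pointed to two barriers. First, players in a general instance interact through long alternating paths, which create dependencies that their Lov\'asz Local Lemma arguments do not control. Second, the earlier rounding algorithms serve only a fraction of the unsatisfied players, and repeating them costs a logarithmic factor.

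The arborescences above resemble those of directed network design. For Degree-Bounded Directed Steiner Tree, Guo, Kortsarz, Laekhanukit, Li, Vaz and Xian~\cite{GKLLVX}, building on \cite{GLL19,GN20}, encode a solution as a shallow tree of short \emph{states}. They search a super-tree containing all such state trees, accept an output in which a vertex has several copies, and then bound the number of copies. Bamas, Li and Rohwedder~\cite{BLR25} extended this framework to a class of dynamic programs and recovered the guarantees of \cite{CCK09} from it. Our algorithm also creates copies, and we show that, for Santa Claus, repeated copies can be removed at a constant loss.

\subsection{Our Results}

Throughout, $n=|P|+|J|$. Each $f_p$ is monotone and submodular, has $f_p(\emptyset)=0$, and is given by a value oracle.

\begin{theorem}\label{thm:santa}
For every integer $\alpha\in[2,n]$, the Santa Claus problem with monotone submodular valuations has a deterministic $O(\alpha)$-approximation algorithm with running time $n^{O(\log n/\log\alpha)}$. In particular, it has an $O(1)$-approximation algorithm with running time $n^{O(\log n)}$.
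\end{theorem}

As far as we know, a constant ratio in quasi-polynomial time is new even for Max-Min Degree Arborescence. Taking $\alpha=\lceil n^{\delta}\rceil$ recovers the polynomial-time guarantees of \cite{CCK09,BMR25}.

Our second result concerns makespan minimization on unrelated machines, where the classical ratio is $2$~\cite{LST90}. When only two finite processing times occur, Bamas, Lindermayr, Megow, Rohwedder and Schl\"oter~\cite{BLMRS24} reduced the task of beating $2$ to that of approximating Santa Claus within a constant. With Theorem~\ref{thm:santa}, their reduction (recalled in Appendix~\ref{sec:appendix}) gives the following.

\begin{theorem}\label{thm:makespan}
For an absolute constant $\delta>0$, there is a quasi-polynomial time $(2-\delta)$-approximation algorithm for makespan minimization on unrelated machines with processing times in $\{s_1,s_2,\infty\}$, where $s_1,s_2$ are part of the input.
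\end{theorem}

\paragraph{Remark} The ratio we prove is $2^{367}\alpha$; the constants are chosen to make the inequalities easy to check. We make no claim about a constant ratio in polynomial time. Only the search in Section~\ref{sec:state} takes super-polynomial time.

\subsection{Our Techniques}

Suppose some players are matched to single items of large value. If another player collects a bundle of small items, each of these items may displace a matched player along an alternating path, and that player then needs a bundle too. So a solution unfolds into trees, which can be made shallow~\cite{BCG09,CCK09}.

Similarly to \cite{GKLLVX}, we describe each tree node by a state, explore the super-tree of all sequences of states, and allow players and items to have several copies. Our state consists of a player and a \emph{label}: the depth, and the product of the item values on the path from the root. The LP rounding and concentration bound of \cite{GKLLVX} lose logarithmic factors, so we do not use them. Instead we search the super-tree greedily, in the spirit of \cite{CP05,GN20}, and require only that copies \emph{with the same label} be compatible.

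To resolve conflicts between labels, we give the copies weights and let heavier copies displace lighter ones. Each node asks for items of total weight much smaller than its own, so it does little harm. It has reserves of total weight much larger than its own, so it is hard to starve. That a constant loss per level buys exponential slack in the depth was also used in \cite{BR23}. Since labels have two coordinates, we run this selection twice, with two different weight functions.

This serves most of the players in need, and it remains to serve all of them. We use the clustering of \cite{BS06}, inside a round-or-cut loop~\cite{CFLP00}, to form disjoint \emph{groups}, each of which needs one player with a bundle. Multiplicative weights~\cite{AHK12} give $O(\log n)$ partial solutions such that each group is served by half of them. Taking their union would cost a factor of $\log n$. We instead feed trees from them into the selection process one at a time, and raise the weight of a group whose trees are all blocked. The main difficulty is that new trees compete with the reserves of old ones, and the reserves are too large to protect in full. We therefore record how far each reserve is from being used. A new tree must respect the near reserves and may destroy the far ones, and the process steers away from the damage.

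\section{Preliminaries for the Santa Claus Problem}\label{sec:prelim}

\subsection{Notations and Assumptions}

Assume the optimum value $\opt$ is positive. By submodularity, $f_p(\{j\})\le\opt\le nf_p(\{j\})$ for some $p$ and $j$. So we can try polynomially many targets, one of which lies in $(\opt/2,\opt]$, abort any run that exceeds the time bound, and keep the best result. After scaling, we assume $\opt\ge1$ and look for an allocation of value $\epsilon$. We fix
\[
\epsilon=2^{-366}/\alpha,\qquad h=\lfloor\log_\alpha n\rfloor+2,\qquad K=256 .
\]
An item $j$ is \emph{big} for $p$ if $f_p(\{j\})\ge\epsilon$, and \emph{small} for $p$ otherwise. Fix an optimum allocation. Let $P^*$ be the set of players who get no big item in it, and let $x^*\in\{0,1\}^P$ be the indicator vector of $P^*$. A \emph{scale} is an integer power of $16$. For numbers indexed by a set $A$, we write, e.g., $u(A)$ for their sum.

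A \emph{claim} is a copy of an item. A set of players and claims is \emph{independent} if its elements can be matched to distinct items, each player to an item that is big for it and each claim to its own item. This defines a transversal matroid, to which the words \emph{circuit}, \emph{span} and \emph{nullity} (size minus rank) refer. An item occurring in such a set stands for a claim on that item. Recall that a set of nullity one has a unique circuit, and that deleting any element of this circuit makes the set independent.

\begin{claim}\label{claim:count}
Let $A'\subseteq A$ be sets of items, $Q\subseteq Q'$ sets of players and $Y$ a set of claims. If $A\cup Q$ is independent and $A'\cup Y\cup Q'$ spans $A$, then $|A\setminus A'|\le|Y|+|Q'\setminus Q|$.
\end{claim}
\begin{proof}
The set $A'\cup Y\cup Q'$ spans $A\cup Q$, so $|A|+|Q|\le|A'|+|Y|+|Q'|$.
\end{proof}

The next lemma is a standard exchange property. It is proved in Appendix~\ref{sec:appendix}, as are the other two lemmas of this section.

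\begin{lemma}\label{lemma:exchange}
Given independent sets $I_0,I_1$, we can efficiently find an injective partial map $\sigma$ from $I_1\setminus I_0$ to $I_0\setminus I_1$ such that, for every $A\subseteq I_1\setminus I_0$, both $(I_0\cup A)\setminus\sigma(A)$ and $(I_1\setminus A)\cup\sigma(A)$ are independent.
\end{lemma}

\subsection{Partial Solutions and Groups}

The following definitions are relative to an independent set $P_0\subseteq P$.

\begin{definition}[Partial Solution]
A \emph{partial solution} consists of a set $S\subseteq P$ and disjoint bundles $(B_p)_{p\in S}$, with all items of $B_p$ small for $p$, such that $\bigcup_{p\in S}B_p\cup(P_0\setminus S)$ is independent. It \emph{serves} a set $C\subseteq P$ if $S\cap C\ne\emptyset$.

It is a \emph{$\tau$-solution} if each of its items $j$ comes with a scale $u_j\in[\frac1{64n},\epsilon)$ such that, for every $p\in S$, we have $u(B_p)\ge\tau$ and $f_p(B)\ge u(B)$ for all $B\subseteq B_p$.
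\end{definition}

The set $P^*$ with its optimum bundles is a partial solution for every choice of $P_0$.

Let $\mathcal P$ be the set of $x\in\R_{\ge0}^P$ for which there are $z_{pj}\ge0$, one for each pair with $j$ big for $p$, such that $\sum_pz_{pj}\le1$ for all $j$ and $x_p+\sum_jz_{pj}\ge1$ for all $p$. Every $x\ge x^*$ lies in $\mathcal P$. The next lemma adapts the clustering of \cite{BS06}.

\begin{lemma}\label{lemma:groups}
Given $x\in\mathcal P$, we can efficiently find an independent set $P_0\subseteq P$ and disjoint subsets of $P$, called \emph{groups}, such that
\begin{enumerate}[itemsep=0pt,label=(\ref{lemma:groups}\alph*),leftmargin=*]
\item $x(C)\ge1/8$ for every group $C$, and \label{prop:mass}
\item a $3\epsilon$-solution serving all groups can be efficiently turned into an allocation of value at least $\epsilon$. \label{prop:finish}
\end{enumerate}
\end{lemma}

\subsection{Height Reduction}

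As in \cite{BCG09}, discarding the largest subtrees makes a solution shallow.

\begin{lemma}\label{lemma:height}
Given a partial solution, we can efficiently delete at most $\alpha$ items from each bundle and find sets $S=S^0\supseteq S^1\supseteq\dots\supseteq S^h=\emptyset$ with the following property. For $g\in[h]$, let $J^g$ be the union of the remaining bundles of the players in $S^{g-1}$. Then $J^g\cup(P_0\setminus S^g)$ is independent.
\end{lemma}

\subsection{Multi-Solutions}

Our counterpart of the multi-trees of \cite{GKLLVX} is the following.

\begin{definition}[Multi-Solution]
A \emph{node} is a copy of a player $p$. It \emph{owns} claims on distinct items that are small for $p$. Each such claim $a$ has a scale $u(a)\in[\frac1{64n},\epsilon)$, and $f_p(A)\ge u(A)$ for every set $A$ of claims owned by the node. A \emph{multi-solution} is a finite set of nodes together with their claims, each claim having one owner. Nodes and claims are called \emph{objects}.
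\end{definition}

\begin{definition}[Feasible Set]
For a set $Z$ of objects, let $\dem Z$ consist of the claims in $Z$ and the players of $P_0$ that have no copy in $Z$. We call $Z$ \emph{feasible} if $\dem Z$ is independent.
\end{definition}

Adding nodes to a feasible set, or deleting claims from it, keeps it feasible. If every node of a feasible multi-solution owns claims of total $u$-value at least $\tau$, then keeping one copy of each player that occurs gives a $\tau$-solution.

We can now state the two theorems behind our algorithm. In both, $P_0$ and the groups come from applying Lemma~\ref{lemma:groups} to some $x\in\mathcal P$, and $R=\lceil\log_2n\rceil+1$.

\begin{theorem}\label{thm:half}
In time $n^{O(h)}$ we can find one of the following:
\begin{enumerate}[itemsep=0pt,label=(\ref{thm:half}\alph*),leftmargin=*]
\item a vector $c\in[0,1]^P$ with $c\cdot x\ge1/8$ and $c\cdot x^*\le1/64$; \label{out:cut}
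\item a list of $R$ many $2^{-44}$-solutions such that every group is served by at least $R/2$ of them. \label{out:list}
\end{enumerate}
\end{theorem}

\begin{theorem}\label{thm:all}
Given a list as in \ref{out:list}, we can find in polynomial time a $2^{-364}$-solution that serves every group.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:santa}]
We run the ellipsoid method~\cite{GLS88}, starting from a ball containing $[0,2]^P$. We never cut off a point of the box $x^*+[0,\frac1{64n}]^P\subseteq\mathcal P$. If the current center $x$ is outside $\mathcal P$, we separate it from $\mathcal P$ by linear programming. Otherwise we apply Lemma~\ref{lemma:groups} and Theorem~\ref{thm:half}. In case \ref{out:cut}, every $x'$ in the box has $c\cdot x'\le1/32<c\cdot x$, so $c$ gives a cut.

The box has volume at least $(64n)^{-n}$. So case \ref{out:list} occurs within $\poly(n)$ iterations. Since $2^{-364}\ge3\epsilon$, Theorem~\ref{thm:all} and Property~\ref{prop:finish} then give an allocation of value at least $\epsilon$. The ratio is $2/\epsilon=O(\alpha)$ and the running time is $n^{O(h)}$.
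\end{proof}

\paragraph{Organization} Section~\ref{sec:state} builds a multi-solution by searching over state trees. Section~\ref{sec:select} presents the selection process and uses it to prove Theorem~\ref{thm:half}. Section~\ref{sec:all} uses the same process to prove Theorem~\ref{thm:all}.

\section{States and State-Trees}\label{sec:state}

In this section every group $C$ has a given scale $y_C$, and $W=\sum_Cy_C$.

\subsection{Searching the Super-Tree}

\begin{definition}
A \emph{label} is a pair $\ell=(i,\pi)$, where $i\in\{0,\dots,h\}$ is its \emph{depth} and $\pi$ is a scale. A \emph{state} $(p,\ell)$ consists of a player and a label. A label, and any state or object carrying it, has three weights:
\[
w_1(\ell)=2^{8i}\pi,\qquad w_2(\ell)=2^{28i}\pi,\qquad w_3(\ell)=2^{40i}\pi .
\]
\end{definition}

We maintain a global set $X$ of labeled objects, initially empty, and write $X_\ell$ for those with label $\ell$. For each group $C$ in turn, we call $\search(p,(0,y_C))$ for the players $p\in C$ until one call succeeds. The copy of $p$ added by that call is the \emph{root} for $C$. If no call succeeds, we say that $C$ \emph{fails}. The states of a successful call and, recursively, of its successful sub-calls form a \emph{state tree}.

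\begin{algorithm}[H]
\caption{$\search(p,(i,\pi))$}
\begin{algorithmic}[1]
\State $X^{\mathrm{old}}\gets X$, $B\gets\emptyset$
\For{every item $j$ that is small for $p$}
  \State $m\gets f_p(B\cup\{j\})-f_p(B)$; \textbf{if} $m<1/(4n)$ \textbf{then} \emph{skip} to the next item
  \State create a claim $a$ on $j$, with $u(a)$ the largest scale at most $m$ and label $\ell=(i+1,\pi u(a))$
  \If{$\dem{X_\ell}\cup\{a\}$ is dependent and $i+1<h$}
    \State call $\search(p',\ell)$ for the players $p'$ on its circuit, until one call succeeds
  \EndIf
  \State \textbf{if} $\dem{X_\ell}\cup\{a\}$ is now independent \textbf{then} add $a$ to $X$ and $B$ \textbf{else} \emph{reject} $j$ at $\ell$
  \If{$u(B)\ge2^{-20}$}
    \State add to $X$ a copy of $p$ with label $(i,\pi)$ that owns $B$, and \Return success
  \EndIf
\EndFor
\State $X\gets X^{\mathrm{old}}$ and \Return failure
\end{algorithmic}
\end{algorithm}

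A sub-call with label $\ell$ changes $X_\ell$ only by adding a copy of $p'$ when it succeeds, and this breaks the circuit. Every $X_\ell$ is feasible at all times. By submodularity, the final $X$ is a multi-solution, and each of its nodes owns claims of total $u$-value in $[2^{-20},2^{-19}]$. A call makes at most $n^2$ sub-calls, so the running time is $n^{O(h)}$.

The claims \emph{held} by a call are those in $X\setminus X^{\mathrm{old}}$ at its end, before any rollback. For a call with label $\ell$, the set $B$ has $w_1$-weight at most $2^{-19}\cdot2^8w_1(\ell)$. Each claim of $B$ comes with at most one successful sub-call, which has the same label as the claim. Hence
\begin{equation}\label{eq:held}
w_1(\text{claims held by the call})\le\sum_{k\ge1}2^{-11k}w_1(\ell)\le2^{-10}w_1(\ell).
\end{equation}

\subsection{Bounding the Failures}

Many calls can fail. We show that few of the top-level calls for players of $P^*$ do.

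\begin{lemma}\label{lemma:fail}
$\sum_{C\text{ fails}}y_C\,x^*(C)\le2^{-12}W$.
\end{lemma}
\begin{proof}
Apply Lemma~\ref{lemma:height} to $P^*$ and its optimum bundles. We get sets $S^i$ and $J^i$, and bundles $B_p$ with $f_p(B_p)\ge1-\alpha\epsilon$.

We \emph{mark} some failed calls, in order of depth. At depth $0$, for each failing group $C$, we mark the calls for the players of $C\cap P^*$. At depth $i\ge1$, consider each state $(p,(i,\pi))$ with $p\in S^i$ that is the state of a failed direct sub-call of a marked call. For each such state we mark exactly one such sub-call. So the marked calls have distinct states, and all ancestors of a marked call are marked. Let $\Delta$ be the total $w_1$-weight of their states. It suffices to show $\Delta\le2^{-12}W$.

For a label $\ell$ of depth $i\ge1$, define three sets:
\begin{itemize}[itemsep=0pt]
\item $D_\ell$ consists of the players $p$ such that $(p,\ell)$ is the state of a marked call;
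\item $Y_\ell$ consists of the claims with label $\ell$ that are in the final $X$ or are held by a marked call;
\item $A_\ell$ consists of the items of $J^i$ that are rejected at $\ell$ by a marked call.
\end{itemize}
By \eqref{eq:held}, $\sum_\ell w_1(\ell)|Y_\ell|\le2^{-10}(W+\Delta)$.

Suppose a marked call rejects an item at $\ell$, and consider the circuit. Each claim in $X$ at this moment is held by this call, by one of its ancestors, or by an earlier successful top-level call. So the other claims on the circuit lie in $Y_\ell$. Any player of $S^i$ on the circuit was tried without success (recall that $S^h=\emptyset$), and so lies in $D_\ell$. Thus $A_\ell$ is spanned by $Y_\ell\cup\big(P_0\setminus(S^i\setminus D_\ell)\big)$. As $A_\ell\cup(P_0\setminus S^i)$ is independent, Claim~\ref{claim:count} gives $|A_\ell|\le|Y_\ell|+|D_\ell|$. Therefore
\begin{equation}\label{eq:upper}
\sum_\ell w_1(\ell)|A_\ell|\le2^{-10}(W+\Delta)+\Delta .
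\end{equation}

For a lower bound, take a marked call for a player $p$. Its final set $B$ has $f_p(B)\le16u(B)<2^{-16}$. By submodularity, the values $m$ computed for the items of $B_p\setminus B$ sum to at least $f_p(B_p)-f_p(B)\ge3/4$. Skipped items contribute at most $1/4$. So the rejected items of $B_p$ have total $u$-value at least $1/32$, and their labels have total $w_1$-weight at least $8$ times that of the call.

For each player and depth, keep only the marked call with the largest $\pi$. The kept calls have weight at least $\frac{15}{16}\Delta$. As the bundles $B_p$ are disjoint, they contribute distinct (item, label) pairs. So the left side of \eqref{eq:upper} is at least $7.5\Delta$, and $\Delta\le2^{-10}W/6\le2^{-12}W$.
\end{proof}

\section{From Multi-Solutions to Partial Solutions}\label{sec:select}

This section describes a process that selects a feasible part of a multi-solution. We allow the multi-solution to grow over time, because Section~\ref{sec:all} needs this.

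\subsection{Systems}

A \emph{system} is a multi-solution in which every object has a \emph{block}, a \emph{weight} $w$ that is a scale, and a \emph{distance} in $\{0,1,2,\dots\}$. A claim and its owner may be in different blocks. Objects at distance $0$ are \emph{active}; the others are reserves. Define
\[
Z(b,\lambda,d)=\{\text{objects in block $b$ that are active with $w>\lambda$, or have $w=\lambda$ and distance}\le d\}.
\]
We maintain the following properties.
\begin{enumerate}[label=(P\arabic*),itemsep=0pt,leftmargin=*]
\item When a node $v$ enters the system, its claims have total weight in $[Kw(v),2Kw(v)]$, and each of them has weight at most $w(v)/16$. \label{P:weight}
\item The claims of a node at distance $d\ge1$ are at distance $d+1$. The claims of an active node are at distance $0$ or $1$. \label{P:dist}
\item $Z(b,\lambda,d)$ is feasible for every block $b$, scale $\lambda$ and $d\ge0$. \label{P:feas}
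\end{enumerate}
In particular, the active objects of each block form a feasible set. To \emph{cancel} a claim is to delete it from the system. Let $\loss(v)$ be the total weight of the cancelled claims of $v$, and let $d(v)$ be the distance of $v$. We measure the damage to the reserves by
\[
\Psi=\sum_{v:\ d(v)\ge1}2^{-d(v)}\loss(v).
\]

\begin{definition}[Insertion]
An \emph{insertion} adds new nodes with their claims, and may cancel claims at distance at least $2$. No new claim is active, and the new active nodes are called \emph{roots}. We require that \ref{P:weight}--\ref{P:feas} hold afterwards, and that $\Psi$ grows by at most the total weight of the new roots.
\end{definition}

\subsection{The Selection Process}

The process uses two subroutines.

\paragraph{Repairs.} Suppose \ref{P:feas} holds, except that for one block $b$ and the scales $\lambda\le\lambda_0$ the sets $\dem{Z(b,\lambda,d)}$ may have nullity one. We visit these sets by decreasing $\lambda$, and for each $\lambda$ by increasing $d$. Without its claims of weight $\lambda$ and distance exactly $d$, the set $Z(b,\lambda,d)$ is feasible. Indeed, it then consists of some nodes together with $Z(b,\lambda,d-1)$, or with $Z(b,16\lambda,0)$ if $d=0$. So if $\dem{Z(b,\lambda,d)}$ has a circuit, the circuit contains such a claim, and we cancel it. This \emph{repair} restores \ref{P:feas}. It cancels at most one claim for each weight $\lambda\le\lambda_0$ and each distance.

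\paragraph{Cones.} The \emph{cone} of a claim $a$ at distance $1$ is the union of sets $A_d$ of claims and $N_d$ of nodes, both at distance $d$, for $d=1,2,\dots$. Start with $A_1=\{a\}$. Given $A_d$, do the following for each block $b$ and scale $\lambda$. Let $A$ be the part of $A_d$ with block $b$ and weight $\lambda$. Apply Lemma~\ref{lemma:exchange} to $I_0=\dem{Z(b,\lambda,d-1)}$ and $I_1=\dem{Z(b,\lambda,d)}$. Each player of $\sigma(A)\subseteq I_0\setminus I_1$ has a copy with block $b$, weight $\lambda$ and distance $d$. Let $N$ contain one such copy for each of these players, and add $N$ to $N_d$. By the lemma,
\begin{equation}\label{eq:cone}
Z(b,\lambda,d-1)\cup A\cup N\quad\text{and}\quad Z(b,\lambda,d)\setminus(A\cup N)\quad\text{are both feasible.}
\end{equation}
Finally, $A_{d+1}$ consists of the claims currently owned by the nodes of $N_d$. We have $w(N_d)\le w(A_d)$, so \ref{P:weight} gives
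\begin{equation}\label{eq:conesize}
w(A_{d+1})\le(2K)^dw(a).
\end{equation}

An active node $v$ is \emph{hungry} if its active claims weigh less than $w(v)/16$. The process repeats Algorithm~\ref{alg:step} as long as some node is hungry.

\begin{algorithm}[H]
\caption{one step for a hungry node $v$}\label{alg:step}
\begin{algorithmic}[1]
\If{$v$ has no claim at distance $1$}
  \State \emph{kill} $v$: delete $v$ and its claims, and repair
\Else
  \State pick a claim $a$ of $v$ at distance $1$, and compute its cone
  \State let $\psi$ be the contribution of the nodes in the cone to $\Psi$
  \If{$\psi\le w(a)$}
    \State \emph{promote} $a$: decrease the distance of every object in the cone by $1$, and repair
  \Else
    \State \emph{discard} $a$: cancel $a$, and increase the distance of every other object in the cone by $1$
  \EndIf
\EndIf
\end{algorithmic}
\end{algorithm}

Property~\ref{P:dist} is preserved, since the nodes of a cone move together with their claims. For \ref{P:feas} there are three cases.
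\begin{itemize}[itemsep=0pt]
\item A kill adds at most one player to $\dem{Z(b,\lambda,d)}$, and only if $b$ is the block of $v$ and $\lambda\le w(v)$. So the repair applies with $\lambda_0=w(v)$.
\item A promotion turns each $Z(b,\lambda,d-1)$ into the first set in \eqref{eq:cone}. If $b$ is the block of $a$ and $\lambda<w(a)$, the set also gains $a$ and $N_1$. So the repair applies with $\lambda_0=w(a)/16$.
\item A discard leaves each $Z(b,\lambda,0)$ unchanged. For $d\ge1$ it turns $Z(b,\lambda,d)$ into the second set in \eqref{eq:cone}, with $a$ removed. No repair is needed.
\end{itemize}
Each step deletes an object or activates a claim, and active objects stay active until they are deleted. So the number of steps is at most twice the number of objects. When the process stops, the active claims of each active node $v$ weigh between $w(v)/16$ and $w(v)/8$.

\begin{lemma}\label{lemma:process}
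Consider any sequence of insertions and steps, starting from the empty system. Let $W$, $U$ and $D$ be the total weights of the inserted roots, the promoted claims and the killed nodes, respectively. Then $U\le W/5$ and $D\le W/90$.
\end{lemma}
\begin{proof}
Let $E=U/15+16D/15$. For each $d$, the claims that repairs cancel at distance $d$ have total weight at most $E$.

In total, $\Psi$ grows by at most $W$ in insertions, by at most $U$ when cones are promoted, and by at most $\sum_{d\ge2}2^{1-d}E=E$ in repairs. Discarding $a$ lowers $\Psi$ by $\psi/2>w(a)/2$. So the discarded claims weigh at most $2(W+U+E)$.

When a node $v$ becomes active, $\loss(v)\le2w(v)$. Indeed, a root has no loss, and otherwise $\loss(v)/2\le\psi\le w(a)=w(v)$. When $v$ is killed, its remaining claims weigh less than $w(v)$. So claims of weight at least $(K-3)w(v)$ were cancelled while $v$ was active, each by a discard or by a repair at distance $0$ or $1$. Hence
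\[
253D\le2(W+U+E)+2E\le2W+3U+5D .
\]

A claim of $v$ is promoted only when $v$ is hungry. So the promoted claims of $v$ that no repair has cancelled weigh at most $w(v)/8$. The nodes that were ever active weigh at most $W+U$. Hence $U\le(W+U)/8+E$, which gives $U\le W/6+2D$. Together with the previous inequality, this yields $242D\le2.5W$. So $D\le W/90$ and $U\le W/5$.
\end{proof}

\subsection{Merging the Labels}

\begin{lemma}\label{lemma:merge}
Let $X$ be a multi-solution with blocks and weights that satisfy \ref{P:weight}. Suppose that for all $b$ and $\lambda$, the set $X_{b,\lambda}$ of objects with block $b$ and weight $\lambda$ is feasible. Let some nodes, of total weight $W$, be designated as roots. In time polynomial in $n$ and $|X|$, we can find a multi-solution $X'\subseteq X$ such that each block of $X'$ is feasible, each node $v\in X'$ keeps claims of total weight in $[w(v)/16,w(v)/8]$, and the roots outside $X'$ weigh at most $W/90$.
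\end{lemma}
\begin{proof}
Give the roots distance $0$. For $d=1,2,\dots$, give distance $d$ to the claims of the nodes at distance $d-1$, one claim at a time. While doing so, we keep the part of each $X_{b,\lambda}$ that already has a distance feasible. If a claim creates a circuit, the circuit is not contained in the independent set $\dem{X_{b,\lambda}}$. So it contains a player with a copy in $X_{b,\lambda}$. This copy has no distance yet, and we give it distance $d$.

The objects that receive a distance satisfy \ref{P:weight}--\ref{P:feas} and have $\Psi=0$. So they form an insertion into the empty system. Run the process, let $X'$ be the set of active objects at the end, and apply Lemma~\ref{lemma:process}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:half}]
Start with $y_C=1$ for every group, and perform $R$ rounds. Each round begins by running the search of Section~\ref{sec:state} from scratch. Let $W=\sum_Cy_C$ and $F=\sum_{C\text{ fails}}y_C$.

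Suppose $F>W/64$. Let $c_p=y_C/F$ if $p$ lies in a failing group $C$, and $c_p=0$ otherwise. Then $c\cdot x\ge1/8$ by Property~\ref{prop:mass}, and $c\cdot x^*\le1/64$ by Lemma~\ref{lemma:fail}. We return $c$.

Otherwise we apply Lemma~\ref{lemma:merge} twice. The first time, the weight of an object is $w_2$ and its block is the value of $w_3$. These two numbers determine the label, so each $X_{b,\lambda}$ is feasible. Each node owns $u$-value in $[2^{-20},2^{-19}]$ and each claim has $u$-value below $\epsilon$, so \ref{P:weight} holds. Each node of the output owns $u$-value in $[2^{-32},2^{-31}]$.

The second time, we use this output with a single block and the weights $w_3$. Property~\ref{P:weight} holds again. Objects of equal weight formed a block of the first output, so they form a feasible set. The result is a feasible multi-solution in which every node owns $u$-value at least $2^{-44}$. We add the corresponding $2^{-44}$-solution to the list.

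The groups it does not serve have weight at most $W/64+2W/90\le W/15$. We end the round by multiplying their $y_C$ by $16$, which at most doubles $W$. A group missed in more than $R/2$ rounds would end with $y_C>4^R>n2^R$, which is impossible.
\end{proof}

\section{Serving All Groups}\label{sec:all}

In this section we prove Theorem~\ref{thm:all}. Apply Lemma~\ref{lemma:height} to each of the $R$ given solutions, and call the results \emph{guides}. For an item $j$ of a guide, let $\theta_j=2^{360}u_j$. This is a scale, and
\[
\theta_j\le1/16,\qquad \theta(B_p)\ge2^{360}(2^{-44}-\alpha\epsilon)\ge2^{312}\quad\text{for every bundle $B_p$ of the guide.}
\]
We build a system with a single block, and write $Z(\lambda,d)$ for its sets. Every node is copied from a guide. If it has weight $\lambda$, then its claim on $j$ has weight $\lambda\theta_j$ and $u$-value $u_j$.

Let $Y(\lambda,d)$ be the set of all claims that have belonged to $Z(\lambda,d)$ so far, including deleted ones. It grows with $d$ and with time.

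\subsection{Good Items and Good Players}

Fix a guide, with its sets $S^g$ and $J^g$. Order the items of $J^1$, once and for all, so that every $J^g$ is a prefix. We define what can be used at generation $g$ of a new tree, by downward induction on $g$.

\begin{definition}\label{def:good}
Let $V(h,\lambda)=\emptyset$ for every scale $\lambda$. For $g=h,\dots,1$ and every scale $\lambda$:
\begin{itemize}[itemsep=0pt]
\item An item $j\in J^g$ is \emph{$(g,\lambda)$-good} if it is not spanned by
\[
Y(\lambda,30g)\ \cup\ \big(P_0\setminus V(g,\lambda)\big)\ \cup\ \{\text{items preceding }j\}.
\]
\item $V(g-1,\lambda)$ is the set of $p\in S^{g-1}$ with $\theta\big(\{j\in B_p: j\text{ is $(g,\lambda\theta_j)$-good}\}\big)\ge K$.
\end{itemize}
\end{definition}

\begin{claim}\label{claim:mono}
For $1\le g<h$, every $(g+1,\lambda)$-good item is $(g,\lambda)$-good. Moreover, all sets $V(g,\lambda)$, $0\le g\le h$, only shrink over time.
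\end{claim}
\begin{proof}
Suppose $V(g+1,\lambda)\subseteq V(g,\lambda)$ for all $\lambda$, as is the case for $g=h-1$. Then for $j\in J^{g+1}$, the displayed set for $g$ is contained in the one for $g+1$. This proves the first statement for $g$. As $S^g\subseteq S^{g-1}$, it also gives $V(g,\lambda)\subseteq V(g-1,\lambda)$, which continues the induction. The second statement follows by downward induction on $g$ as well, since the sets $Y(\lambda,d)$ only grow.
\end{proof}

\subsection{Inserting a Tree}

For $p\in V(g,\lambda)$, to \emph{create a node for $(p,g,\lambda)$ at distance $d$} means the following. We add a copy of $p$ with weight $\lambda$, distance $d$ and \emph{generation} $g$. Among the items $j\in B_p$ that are $(g+1,\lambda\theta_j)$-good, we choose a minimal set of total $\theta$-value at least $K$. The node gets a claim on each of them, at distance $d+1$ and of generation $g+1$. This respects \ref{P:weight} and \ref{P:dist}.

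Algorithm~\ref{alg:insert} takes a guide, a scale $y$ and a player $p\in V(0,y)$. Throughout the call, goodness and the sets $V(g,\lambda)$ refer to the moment just before it. Objects created during the call are \emph{new}.

\begin{algorithm}[H]
\caption{$\mathrm{insert}(p,y)$}\label{alg:insert}
\begin{algorithmic}[1]
\State create a node for $(p,0,y)$ at distance $0$; this is the root
\For{$d=1,2,\dots$, and for each $d$ every scale $\lambda$}
  \State let $Z'$ be $Z(\lambda,d)$ without its new claims
  \For{every new claim $a\in Z(\lambda,d)$ of generation $g\ge d/30$, by non-increasing $g$}
    \State add $a$ to $Z'$
    \If{$\dem{Z'}$ has a circuit}
      \State pick a player $p'\in V(g,\lambda)$ on the circuit \label{line:pick}
      \State create a node for $(p',g,\lambda)$ at distance $d$, and add the node to $Z'$
    \EndIf
  \EndFor
  \State cancel as few claims of weight $\lambda$ and distance $d$ as possible to make $Z(\lambda,d)$ feasible \label{line:cancel}
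\EndFor
\end{algorithmic}
\end{algorithm}

Notice that one claim can cause a node to be created for several values of $d$.

\begin{lemma}\label{lemma:insert}
Algorithm~\ref{alg:insert} is well defined, runs in polynomial time, and performs an insertion. For every $d\ge1$, the claims it creates at distance at most $d$ weigh at most $513^dy$.
\end{lemma}
\begin{proof}
The set $Z'$ contains all new nodes of weight $\lambda$, so the player $p'$ has no new copy of this weight yet. Thus new nodes of equal weight are copies of distinct players. As the bundles of the guide are disjoint, new claims of equal weight are on distinct items.

Consider Line~\ref{line:pick}. The set $Z'$ is feasible when it is defined, because it arises from the old $Z(\lambda,d)$ by cancelling claims and adding nodes. It stays feasible after each iteration of the inner loop, so the circuit is unique and contains $a$. The old claims on the circuit lie in $Y(\lambda,d)\subseteq Y(\lambda,30g)$. The new claims on it have generation at least $g$, so their items are $(g,\lambda)$-good by Claim~\ref{claim:mono}. Let $j$ be the last of these items in the order of the guide. If the circuit had no player of $V(g,\lambda)$, it would show that $j$ is not $(g,\lambda)$-good. So $p'$ exists.

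Consider Line~\ref{line:cancel}. Let $r$ be the number of new claims in $Z(\lambda,d)$ of generation less than $d/30$. As $Z'$ is feasible, $\dem{Z(\lambda,d)}$ has nullity at most $r$. Without the claims of weight $\lambda$ and distance $d$ it is independent, because $Z(\lambda,d-1)$ is feasible. Extending this independent set to a basis shows that at most $r$ claims are cancelled. In particular, nothing is cancelled unless $d>30$. Later iterations do not add objects to $Z(\lambda,d)$, so \ref{P:feas} holds at the end.

No node is created for $d>30h$. The new objects have $O(h\log n)$ different weights, with at most $n$ nodes and $n$ claims of each weight. The loop can be restricted to these weights, and stopped once $d$ exceeds $30h$ and all distances in the system. So the running time is polynomial in $n$, the size of the system and its largest distance.

Let $m(g,d)$ be the total weight of the claims of generation $g$ created at distance at most $d$. Then $m(1,d)\le2Ky$. For $g\ge1$, the nodes of generation $g$ created at distance exactly $d$ weigh at most $m(g,d)$. So $m(g+1,d)\le2K\sum_{d'=1}^{d-1}m(g,d')$, and by induction
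\[
m(g,d)\le(2K)^g\binom{d-1}{g-1}y .
\]
Summing over $g$ gives at most $(2K+1)^dy=513^dy$. Finally, we use $\binom{d-1}{g-1}\le2^{g-1}(3/2)^{d-1}$ and $(3/4)^{30}\le2^{-12}$ to bound the growth of $\Psi$ by
\[
\sum_{g\ge1}\sum_{d>30g}2^{1-d}m(g,d)\le y\sum_{g\ge1}2^{10g-1}\cdot4\Big(\frac34\Big)^{30g}\le2y\sum_{g\ge1}4^{-g}\le y .\qedhere
\]
\end{proof}

\subsection{The Algorithm and its Analysis}

Start with the empty system and $y_C=1$ for every group. While some group $C$ has no player with an active copy, do one of the following.
\begin{itemize}[itemsep=0pt]
\item If some guide has a player $p\in C\cap V(0,y_C)$, call $\mathrm{insert}(p,y_C)$ with this guide. Then run the selection process until no node is hungry.
\item Otherwise, we say that $C$ is \emph{blocked} at $y_C$, and we multiply $y_C$ by $16$.
\end{itemize}
Consider the end of any iteration, and let $W$, $U$ and $D$ be as in Lemma~\ref{lemma:process}.

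\begin{claim}\label{claim:near}
For every $d\ge1$, we have $\sum_\lambda\lambda|Y(\lambda,d)|\le2^{10d}W$.
\end{claim}
\begin{proof}
A claim of $Y(\lambda,d)$ that is heavier than $\lambda$ has been active. Such claims contribute at most $U/15$ to the sum. A claim of $Y(\lambda,d)$ with weight $\lambda$ was either created at distance at most $d$, or moved from distance $d+1$ to $d$ in a promotion. By Lemma~\ref{lemma:insert} and \eqref{eq:conesize}, these claims contribute at most $513^dW+512^dU$. Now use $U\le W/5$.
\end{proof}

\begin{lemma}\label{lemma:bad}
For every guide, $\sum_\lambda\lambda|S^0\setminus V(0,\lambda)|\le2^{-10}W$.
\end{lemma}
\begin{proof}
Define
\[
\mu_g=\sum_\lambda\lambda\,|S^g\setminus V(g,\lambda)|,\qquad
\nu_g=\sum_\lambda\lambda\,\big|\{j\in J^g: j\text{ is not $(g,\lambda)$-good}\}\big| .
\]
By induction along the order of the items, $J^g$ is spanned by its $(g,\lambda)$-good items together with $Y(\lambda,30g)\cup(P_0\setminus V(g,\lambda))$. The set $J^g\cup(P_0\setminus S^g)$ is independent. So Claims~\ref{claim:count} and \ref{claim:near} give $\nu_g\le2^{300g}W+\mu_g$.

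If $p\in S^{g-1}\setminus V(g-1,\lambda)$, then the items $j\in B_p$ that are not $(g,\lambda\theta_j)$-good have total $\theta$-value at least $2^{312}-K\ge2^{311}$. The pair $(j,\lambda\theta_j)$ determines $(p,\lambda)$. Hence $2^{311}\mu_{g-1}\le\nu_g$. As $\mu_h=0$, the two inequalities give
\[
\mu_0\le\sum_{g\ge1}2^{-311g}\,2^{300g}W\le2^{-10}W.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:all}]
Let $F$ be the sum of $y$ over all pairs $(C,y)$ such that $C$ has been blocked at $y$. For such a pair, each of the at least $R/2$ guides serving $C$ had a player of $C$ in $S^0\setminus V(0,y)$. By Claim~\ref{claim:mono}, it still does. The groups are disjoint, so summing Lemma~\ref{lemma:bad} over the guides gives $FR/2\le2^{-10}WR$. Thus $F\le2^{-9}W$.

Consider an iteration that inserts a root of weight $y$ for $C$. There are three possibilities: it is the first iteration for $C$ and $y=1$; the previous iteration for $C$ found it blocked at $y/16$; or the previous iteration for $C$ inserted a root of weight $y$ that has since been killed. By Lemma~\ref{lemma:process},
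\[
W\le n+16F+D\le n+W/32+W/90 ,
\]
so $W\le2n$. Every iteration increases $W+F$ by at least $1$, so there are $O(n)$ iterations. Hence the numbers of objects and steps are polynomial. So are all distances, since a step raises them by at most $1$.

At the end, the active objects form a feasible multi-solution that contains a copy of a player from every group. No node is hungry, so each active node has active claims of total $u$-value at least $2^{-360}/16$. This gives a $2^{-364}$-solution that serves every group.
\end{proof}

\appendix
\section{Omitted Proofs}\label{sec:appendix}

\begin{proof}[Proof of Lemma~\ref{lemma:exchange}]
Let $M_0$ and $M_1$ match $I_0$ and $I_1$ to items. Each $a\in I_1\setminus I_0$ is an end of a path in $M_0\triangle M_1$. The other end is an item or an element of $I_0\setminus I_1$; in the latter case we call it $\sigma(a)$. These paths are disjoint. Switching $M_0$, respectively $M_1$, along the paths that start in $A$ gives matchings for the two sets in the statement.
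\end{proof}

\begin{proof}[Proof of Lemma~\ref{lemma:groups}]
Let $z$ witness $x\in\mathcal P$. By shifting mass around cycles, which preserves all row and column sums, we may assume that the support of $z$ is a forest. Ignore isolated items, and root each tree at a player. If a player $p$ has a parent item $j$ with $z_{pj}>1/2$, we call $j$ a \emph{link} between $p$ and the parent of $j$. An item is a link at most once, and it is big for both players it joins. The links partition the players into trees, which we call \emph{clusters}.

Suppose a player $t$ of a cluster $T$ has a child item that is not a link. We match $t$ to this item and every other player of $T$ to its link towards $t$, and put all of $T$ into $P_0$.

Otherwise, the players of $T$ use only the $|T|-1$ links of $T$, and at most half of the parent item of the top player. So $x(T)\ge1/2$. Choose a \emph{center} $t\in T$ such that each component of $T-t$, called a \emph{branch}, has $x$-mass at most $x(T)/2$. Match every other player of $T$ to its link towards $t$, and put $T\setminus\{t\}$ into $P_0$. If $x_t\ge x(T)/4$, make $\{t\}$ a group. If not, sort the branches by decreasing mass and take the shortest prefix of mass at least $x(T)/4$. Its mass is at most $x(T)/2$, so the remaining branches also have mass at least $x(T)/4$. These two unions of branches become groups. Now $P_0$ is independent and \ref{prop:mass} holds.

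For \ref{prop:finish}, take a $3\epsilon$-solution $(S,(B_p)_{p\in S})$ serving all groups. Let $M_1$ be a matching for $\bigcup_pB_p\cup(P_0\setminus S)$. For each center $t\notin S$, two different branches contain players of $S$. We shift the links on the paths to these two players one step towards $t$. This turns the matching constructed above into an assignment $M_2$ of distinct big items, with one item for each player of $P_0\setminus S$ and two for each center outside $S$.

As in \cite{ST93}, sort each $B_p$ by decreasing $u$-value and split it into consecutive pairs, dropping a leftover item. Form a bipartite multigraph that joins each pair to its two items, and each player outside $S$ to its items in $M_1$ and $M_2$. All pairs and all these players have degree $2$, and each item has degree at most $2$. By Hall's theorem, some matching covers all pairs and all these players. Every player outside $S$ gets a big item. Every $p\in S$ gets one item from each of its pairs, and so receives value at least $(u(B_p)-\epsilon)/2\ge\epsilon$.
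\end{proof}

\begin{proof}[Proof of Lemma~\ref{lemma:height}]
Apply Lemma~\ref{lemma:exchange} to $I_0=P_0$ and $I_1=\bigcup_pB_p\cup(P_0\setminus S)$. Form a digraph on $S$ with an arc from $p$ to $\sigma(j)$ for each $j\in B_p$ on which $\sigma$ is defined. Let $s(p)$ be the number of vertices reachable from $p$, including $p$. For each $p$, delete the $\alpha$ outgoing arcs whose heads have the largest $s$-values (all arcs, if there are fewer), and delete the corresponding items from $B_p$.

All in-degrees are at most $1$, so no arc enters a cycle from outside. If $p$ is on a cycle, its successor on the cycle is its unique out-neighbor of largest $s$-value, so this arc is deleted. Thus no remaining arc enters a vertex that was on a cycle. If $p$ is not on a cycle, the vertices reachable from $p$ form a tree, so each remaining arc $(p,p')$ has $s(p')\le s(p)/\alpha$. Hence every remaining path has at most $\lfloor\log_\alpha n\rfloor+1=h-1$ arcs.

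Let $S^g$ consist of the players from which the longest remaining path has at most $h-1-g$ arcs. Then $\sigma(J^g)\subseteq S^g$. So $J^g\cup(P_0\setminus S^g)$ is contained in the independent set $(P_0\cup J^g)\setminus\sigma(J^g)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:makespan}]
This is the reduction of \cite{BLMRS24}. Let $s_1\le s_2$. Guess the optimum makespan, which has polynomially many possible values, and scale it to $1$. If $s_2>1$, only one processing time is usable and the problem is a bipartite $b$-matching problem. If $s_2\le1/2$, the algorithm of \cite{LST90} finds a schedule of makespan at most $1+s_2\le3/2$. So assume $1/2<s_2\le1$.

Let $k$ be the largest integer that is at most the number of jobs and satisfies $ks_1\le1$. Give each machine one slot of size $s_2$ and $k$ slots of size $s_1$, and let $t=s_2+ks_1-1\le1$. A job \emph{fits} a slot if its processing time on that machine is at most the size of the slot. The optimum schedule matches the jobs to slots they fit, and leaves free slots of total size at least $t$ on each machine. If $t\le0$, any matching of jobs to slots they fit is optimal.

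If $t>0$, form an additive Santa Claus instance whose items are the slots. Each job is a player with value $1$ for the slots it fits. Each machine is a player that values its own slots by their sizes. All other values are $0$. The optimum is at least $t$. So Theorem~\ref{thm:santa} gives every player value at least $t/\rho$, for an absolute constant $\rho\ge2$. Every job gets a slot, and every machine has load at most $1+t-t/\rho\le2-1/\rho$.
\end{proof}

\end{document}
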